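# Submanifolds of ∂∂̄-manifolds and the failure of bimeromorphic invariance of the ∂∂̄-lemma

Claude

*Autonomous unpublished manuscript*

## Abstract

We use averaging and Cartan's formula to reduce the $\partial\bar\partial$-lemma, for certain quotients of elliptic bundles, to a computation with invariant forms. We deduce that every principal elliptic bundle over a compact Riemann surface, for instance the standard Hopf surface, is a smooth divisor in a simply connected compact threefold satisfying the lemma. As an application, the $\partial\bar\partial$-lemma is a bimeromorphic invariant exactly in dimensions $n\le3$. We also show that one blow-up of a $\partial\bar\partial$-manifold can produce a nonzero differential on any prescribed page of the Frölicher spectral sequence. In particular, degeneration at $E_1$ is a bimeromorphic invariant exactly in dimensions $n\le4$.

**Keywords:** $\partial\bar\partial$-lemma, Bimeromorphic invariants, Invariant forms, Elliptic bundles, Frölicher spectral sequence.

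# Chapter 1. Introduction

We have two goals. Both concern the behavior of Hodge theory under bimeromorphic maps of compact complex manifolds.

The first is to decide whether the $\partial\bar\partial$-lemma is a bimeromorphic invariant. Deligne, Griffiths, Morgan and Sullivan [DGMS, Theorem 5.22] proved that if a modification of $X$ satisfies the lemma, then so does $X$. Alessandrini [Al] asked whether the converse holds.

The second is to answer the same question for the degeneration of the Frölicher spectral sequence.

The best earlier results that we know come from the blow-up formulas of Rao–Yang–Yang [RYY], Yang–Yang [YY], Angella–Suwa–Tardini–Tomassini [ASTT], Stelzig [St1] and Meng [Me]. Together with weak factorization, they show that the lemma is a bimeromorphic invariant in dimensions at most $3$, and that degeneration at $E_1$ is one in dimensions at most $4$. They also show that the first question is equivalent to a third: does every submanifold of a $\partial\bar\partial$-manifold satisfy the lemma? We answer all three questions negatively, in every dimension that these results leave open.

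Our tool comes from Jahnke's dissertation [Ja], which extends the method of Chevalley and Eilenberg [CE] to invariant elliptic structures on compact Lie groups. There, averaging embeds the invariant cohomology in the full one, and Cartan's formula together with ellipticity is used to eliminate the non-invariant part. What remains is then separated along the fiber and the base of a fibration. We apply this scheme to Bott–Chern classes on an elliptic bundle. The obstruction to the lemma then sits in a small complex, where we can see how a finite group acts on it.

Other ingredients also have precedents. Invariant forms on torus bundles were used by Höfer [Ho]. The observation that a finite quotient can remove the obstruction to the lemma appears in [ASTT] for the Iwasawa manifold, and Angella and Kasuya [AK] showed that the lemma depends on the lattice for Nakamura manifolds. Our threefolds are twisted versions of the Borcea–Voisin quotients [Vo]. Nilmanifolds with arbitrarily late degeneration were first constructed by Bigalke and Rollenske [BR].

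We now describe the results. Manifolds are compact, connected and complex unless stated otherwise, and dimensions are complex. For a line bundle $L$ and $0<|q|<1$, let $L^\times$ be the complement of the zero section and put
$$L_q=L^\times/q^{\mathbb Z}.$$
This is a principal bundle whose fiber is the elliptic curve $\mathbb C^*/q^{\mathbb Z}$. The standard Hopf surface is $\mathcal O_{\mathbb P^1}(-1)_q$.

In Theorem 3.2.1 we prove that *every principal elliptic bundle over a curve is a smooth divisor in a simply connected $\partial\bar\partial$-threefold*. This covers the standard Hopf surface and all primary Kodaira surfaces. Dimension three is the least in which a non-Kähler proper submanifold can occur. In Theorem 3.2.2 we embed every bundle $L_q$ over a projective manifold in a simply connected $\partial\bar\partial$-manifold.

Theorem 3.3.1 settles the first question: *for every $n\ge4$ there is a simply connected $\partial\bar\partial$-manifold of dimension $n$ whose blow-up along a smooth surface has odd third Betti number*. This blow-up is not even homotopy equivalent to a $\partial\bar\partial$-manifold. Example 3.4.2 shows that a simply connected $\partial\bar\partial$-threefold with trivial canonical bundle can also contain a Hopf surface.

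Theorem 4.3.1 settles the second question: *for every $r\ge1$ and $n\ge12r-7$, some $\partial\bar\partial$-manifold of dimension $n$ has a blow-up with nonzero Frölicher differential $d_r$*. For $r=1$ the bound $n\geq5$ is sharp.

We do not know whether every compact complex manifold embeds in a $\partial\bar\partial$-manifold. Our method says nothing about Inoue surfaces, for example.

# Chapter 2. The ∂∂̄-lemma and invariant forms

This chapter introduces a vector space that measures the failure of the lemma. We show that invariant forms compute it on an elliptic bundle. We then give two conditions under which a finite group fixes no nonzero vector in it.

## 2.1 Preliminaries on double complexes

A double complex $A$ is a bigraded complex vector space, nonzero in finitely many bidegrees, with anticommuting differentials $\partial,\bar\partial$ of bidegrees $(1,0)$ and $(0,1)$. We write $H(A)$ for the cohomology of $d=\partial+\bar\partial$. The double complex of smooth forms on $X$ is denoted by $A_X$. A *dot* is a one-dimensional double complex. A *square* is one with a basis $a,\partial a,\bar\partial a,\partial\bar\partial a$, where $a$ has pure type.

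**Definition 2.1.1.** The *defect* of $A$ is
$$N(A)=\frac{\ker\partial\cap\ker\bar\partial\cap\operatorname{im}d}{\operatorname{im}\partial\bar\partial}.$$
We put $N(X)=N(A_X)$, and call $X$ a *$\partial\bar\partial$-manifold* if $N(X)=0$.

The functor $N$ is additive. Hence $N(A^\Gamma)=N(A)^\Gamma$ for a finite group $\Gamma$ acting on $A$. The space $N(X)$ is the kernel of the map from Bott–Chern to de Rham cohomology, so it is finite dimensional.

An *$E_1$-isomorphism* is a morphism inducing isomorphisms on $\partial$- and $\bar\partial$-cohomology. We shall use the following known results.

**Theorem 2.1.2.**

1. [DGMS, §5] We have $N(A)=0$ if and only if $A$ is a direct sum of dots and squares. Kähler manifolds are $\partial\bar\partial$-manifolds. On a $\partial\bar\partial$-manifold, the Betti numbers of odd degree are even and the Frölicher spectral sequence degenerates at $E_1$.
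2. [St2] An $E_1$-isomorphism induces isomorphisms on total cohomology, on Bott–Chern cohomology, and on the Frölicher spectral sequence from $E_1$ on. In particular, it induces an isomorphism on $N$.
3. [St1] Let $\widetilde X$ be the blow-up of $X$ along a submanifold $Y$ of codimension $c\ge2$. Then $A_{\widetilde X}$ is joined by a chain of $E_1$-isomorphisms to
$$A_X\oplus\bigoplus_{i=1}^{c-1}A_Y[i],$$
where $[i]$ raises bidegrees by $(i,i)$.

Products of $\partial\bar\partial$-manifolds are $\partial\bar\partial$-manifolds. Indeed, the Künneth map is an $E_1$-isomorphism, and tensor products of dots and squares are sums of dots and squares.

**Lemma 2.1.3.** *Let $0\to A'\to A\to A''\to0$ be an exact sequence of double complexes with $N(A')=N(A'')=0$. If $H(A')\to H(A)$ is injective, then $N(A)=0$.*

*Proof.* Let $\alpha\in A$ be $d$-exact and killed by $\partial$ and $\bar\partial$. Its image in $A''$ is $\partial\bar\partial$-exact, so $\alpha'=\alpha-\partial\bar\partial\beta$ lies in $A'$ for some $\beta\in A$. The element $\alpha'$ is killed by $\partial$ and $\bar\partial$ and is $d$-exact in $A$. By injectivity it is $d$-exact in $A'$, and therefore it is $\partial\bar\partial$-exact. ∎

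**Lemma 2.1.4.** *Let $\sigma$ be a holomorphic involution of $Z$. Suppose that each component of its fixed locus $\Phi$ is a $\partial\bar\partial$-manifold of codimension at least $2$. Let $\widehat Z$ be the blow-up of $Z$ along $\Phi$. Then $X=\widehat Z/\sigma$ is a manifold, and $N(X)$ embeds in $N(Z)^\sigma$.*

*Proof.* The involution acts by $-1$ on the normal bundle of $\Phi$. Hence its fixed locus in $\widehat Z$ is the exceptional divisor, and $X$ is smooth.

Pullback by a surjective holomorphic map $f$ between manifolds of equal dimension is injective on $N$. This holds because $f_*f^*$ is multiplication by $\deg f$, and because Bott–Chern cohomology can be computed with currents. We obtain an injection $N(X)\to N(\widehat Z)^\sigma$ and a $\sigma$-equivariant injection $N(Z)\to N(\widehat Z)$. By Theorem 2.1.2(2,3), the spaces $N(Z)$ and $N(\widehat Z)$ have the same finite dimension. So the second injection is bijective. ∎

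## 2.2 Averaging and Lie derivatives

Let an elliptic curve $E=\mathbb C/\Lambda$, with coordinate $t$, act holomorphically on $Z$. Let $v$ be the holomorphic vector field on $Z$ induced by $\partial/\partial t$. Integration over $E$ defines a retraction of double complexes
$$\operatorname{Av}:A_Z\to A_Z^E .$$
The next statement is the Bott–Chern form of the averaging argument in [Ja, Chapter 3].

**Proposition 2.2.1.** *The inclusion $A_Z^E\subset A_Z$ induces an isomorphism on $N$.*

*Proof.* It is injective on $N$ because $\operatorname{Av}$ is a retraction. For surjectivity, it suffices to show that $\alpha-\operatorname{Av}\alpha$ is $\partial\bar\partial$-exact whenever $\partial\alpha=\bar\partial\alpha=0$.

The Lie derivatives along $v$ and $\bar v$ preserve bidegrees. Splitting Cartan's formula by type gives
$$\mathcal L_v=\partial\iota_v+\iota_v\partial,\qquad \bar\partial\iota_v+\iota_v\bar\partial=0,\qquad \mathcal L_{\bar v}=\bar\partial\iota_{\bar v}+\iota_{\bar v}\bar\partial .$$
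If $\beta$ is killed by $\partial$ and $\bar\partial$, then so is $\mathcal L_{\bar v}\beta=\bar\partial\iota_{\bar v}\beta$. Thus
$$\mathcal L_v\mathcal L_{\bar v}\beta=\partial\iota_v\bar\partial\iota_{\bar v}\beta=-\partial\bar\partial(\iota_v\iota_{\bar v}\beta).\tag{2.1}$$

Expand $\alpha=\sum_\psi\alpha_\psi$ in a Fourier series over the characters of $E$. The terms decay rapidly in every $C^k$ norm, and each is killed by $\partial$ and $\bar\partial$. We have $\mathcal L_v\mathcal L_{\bar v}\alpha_\psi=\lambda_\psi\alpha_\psi$, where $\lambda_\psi$ is the eigenvalue of the elliptic operator $\partial^2/\partial t\,\partial\bar t$ on $\psi$. These eigenvalues are bounded away from zero for $\psi\ne1$. So $\beta=\sum_{\psi\ne1}\lambda_\psi^{-1}\alpha_\psi$ is smooth, and (2.1) applies to it. Its left side is then $\alpha-\operatorname{Av}\alpha$. ∎

## 2.3 Elliptic bundles with finite symmetry

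Let $p:Z\to B$ be a principal $E$-bundle over a Kähler manifold. We identify forms on $B$ with their pullbacks and often omit the wedge sign.

By a *connection form* we mean an $E$-invariant $(1,0)$-form $\omega$ such that $\omega(v)=1$ and $d\omega=\gamma$ is a $(1,1)$-form on $B$. Then
$$A_Z^E=A_B\otimes\textstyle\bigwedge(\omega,\bar\omega),\qquad \bar\partial\omega=\gamma,\quad\partial\bar\omega=\bar\gamma,\quad\partial\omega=\bar\partial\bar\omega=0 .$$

Throughout this section, $\Gamma$ is a finite group of automorphisms of $Z$ that normalizes the action of $E$, and therefore acts on $B$. We assume that
$$g^*\omega=\chi(g)\,\omega\qquad(g\in\Gamma)$$
for a *nontrivial* character $\chi$. For a character $\psi$, let $A_B^\psi$ be the $\psi$-eigenspace of $\Gamma$ in $A_B$. It is a direct summand of $A_B$, so $N(A_B^\psi)=0$. Proposition 2.2.1 gives $N(Z)^\Gamma=N(A)$, where
$$A=A_B^{1}\ \oplus\ \bigl(A_B^{\bar\chi}\,\omega\oplus A_B^{\chi}\,\bar\omega\bigr)\ \oplus\ A_B^{1}\,\omega\bar\omega .\tag{2.2}$$
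We filter $A$ by the number of factors $\omega,\bar\omega$. The graded pieces are the three terms of (2.2), with the differentials of $B$.

**Proposition 2.3.1.** *Suppose that $B$ is a surface, that $\int_B\gamma\bar\gamma\neq0$, and that $\chi$ does not occur in $H^1(B,\mathbb C)$. Then $N(Z)^\Gamma=0$.*

*Proof.* We have $\gamma\in A_B^\chi$ and
$$\bar\partial(\omega\bar\omega)=\gamma\bar\omega,\qquad\partial(\omega\bar\omega)=-\bar\gamma\omega,\qquad\partial\bar\partial(\omega\bar\omega)=\gamma\bar\gamma .$$
Hence $\omega\bar\omega$ generates a square $Q\subset A$. Since $H(Q)=0$ and $N(Q)=0$, Lemma 2.1.3 reduces us to proving $N(A/Q)=0$. The graded pieces of $A/Q$ are
$$G_0=A_B^1/\mathbb C\gamma\bar\gamma,\qquad G_1=(A_B^{\bar\chi}/\mathbb C\bar\gamma)\,\omega\oplus(A_B^{\chi}/\mathbb C\gamma)\,\bar\omega,\qquad G_2=(A_B^1/\mathbb C1)\,\omega\bar\omega .$$

Let $x$ be one of $1,\gamma,\bar\gamma,\gamma\bar\gamma$, and let $x'$ be $\gamma\bar\gamma,\bar\gamma,\gamma,1$, respectively. The functional $\alpha\mapsto\int_B\alpha x'$ is supported in one bidegree. It vanishes on $\operatorname{im}\partial+\operatorname{im}\bar\partial$ and is nonzero on $x$. Its kernel is therefore a double subcomplex complementary to $\mathbb Cx$. It follows that $N(G_j)=0$ for $j=0,1,2$, and that dividing by $\mathbb Cx$ just removes the class of $x$ from cohomology.

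The characters $\chi$ and $\bar\chi$ occur in $H^k(B,\mathbb C)$ only for $k=2$. For $k=0,4$ this is because $\chi\ne1$. For $k=1,3$ it follows from the hypothesis, by conjugation and Poincaré duality. Consequently,

- $H(G_0)$ lies in degrees $\le3$;
- $H(G_1)$ lies in degree $3$;
- $H(G_2)$ lies in degrees $\ge3$.

Let $A'\subset A/Q$ be the step of the filtration that is an extension of $G_1$ by $G_0$. Connecting homomorphisms raise degree by one, so $H(G_1)\to H(G_0)$ vanishes. Lemma 2.1.3 gives $N(A')=0$, and $H(A')$ lies in degrees $\le3$. Then $H(G_2)\to H(A')$ vanishes too, and Lemma 2.1.3 gives $N(A/Q)=0$. ∎

**Proposition 2.3.2.** *Let $B=\mathbb P^m\times\mathbb P^m$, and let $x,y$ be the Fubini–Study forms of the factors. Suppose that $\Gamma$ has order two and exchanges the factors, and that $\gamma$ is a nonzero imaginary multiple of $x-y$. Then $N(Z)^\Gamma=0$.*

*Proof.* Let $R\subset A_B$ be the algebra generated by $x$ and $y$. It maps isomorphically to $H(A_B)$. Let $R^\perp$ be its orthogonal for the pairing $\int_B\alpha\beta$. Then $A_B=R\oplus R^\perp$ as double complexes. Both summands are stable under $\Gamma$ and under multiplication by $\gamma=-\bar\gamma$. Hence (2.2) splits as $A=A(R)\oplus A(R^\perp)$.

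The graded pieces of $A(R^\perp)$ have $H=0$ and $N=0$. So $N(A(R^\perp))=0$ by Lemma 2.1.3.

Write $R=R_+\oplus R_-$ for the eigenspaces of $\Gamma$, so that
$$A(R)=R_+\oplus R_-\omega\oplus R_-\bar\omega\oplus R_+\omega\bar\omega .$$
Antisymmetric polynomials are divisible by $x-y$, so $R_-=\gamma R_+$. If $h\in R_+$ and $\gamma^2h=0$, then $\gamma h\in R_-$ is orthogonal to $\gamma R_+=R_-$. The pairing is nondegenerate on $R_-$, so $\gamma h=0$.

Let $K$ be the kernel of $\gamma$ on $R_+$, and let $U$ be a graded complement of $K$ in $R_+$. We have shown that $\gamma:U\to R_-$ is bijective and that $\gamma^2$ is injective on $U$. Therefore $U\omega\bar\omega$ generates a direct sum of squares, equal to
$$\gamma^2U\oplus R_-\omega\oplus R_-\bar\omega\oplus U\omega\bar\omega .$$
A complement is given by $K\omega\bar\omega$ together with a graded complement of $\gamma^2U$ in $R_+$. Both differentials vanish on it. Thus $N(A(R))=0$. ∎

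# Chapter 3. Submanifolds of ∂∂̄-manifolds

In this chapter we divide an elliptic bundle by an involution that inverts the fibers. The involution removes the defect of the total space. A submanifold that is disjoint from its own image survives unchanged in the quotient, and keeps its defect.

## 3.1 Construction of the ambient manifolds

We start from the following data:

- a simply connected projective manifold $B$;
- a holomorphic involution $\sigma\ne\mathrm{id}$ of $B$ that has a fixed point;
- a divisor $D$ on $B$ with $\sigma^*D=-D$;
- a number $q$ with $0<|q|<1$.

Let $p:Z=\mathcal O(D)_q\to B$, with fiber $E=\mathbb C^*/q^{\mathbb Z}$.

Away from the support of $D$, the canonical meromorphic section trivializes $\mathcal O(D)$. In this trivialization we lift $\sigma$ by
$$(b,s)\longmapsto(\sigma b,s^{-1}).$$
If $f$ is a local equation of $D$ near a point $b$, then $u=sf$ is a holomorphic fiber coordinate there. Moreover, $1/(f\circ\sigma)$ is a local equation of $D$ near $\sigma b$. In the two resulting fiber coordinates the lift is $u\mapsto u^{-1}$. It therefore extends to a holomorphic involution of $\mathcal O(D)^\times$. This descends to an involution of $Z$, still denoted by $\sigma$, which normalizes $E$ and sends $v$ to $-v$.

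A Hermitian metric $h$ on $\mathcal O(D)$ gives the connection form $du/u+\partial\log h$. Replacing a connection form $\omega$ by $\frac12(\omega-\sigma^*\omega)$ replaces $\gamma$ by $\frac12(\gamma-\sigma^*\gamma)$. We may thus assume that
$$\sigma^*\omega=-\omega,\qquad[\gamma]=-2\pi i\,c_1(\mathcal O(D)).\tag{3.1}$$

Over each fixed point of $B$, the involution has four fixed points. So its fixed locus $\Phi\subset Z$ is finite over $B^\sigma$. Hence its components are projective and have codimension at least $2$. We define
$$X(B,D)=\widehat Z/\sigma$$
as in Lemma 2.1.4.

**Proposition 3.1.1.** *The manifold $X=X(B,D)$ has the following properties.*

1. *It is simply connected, of dimension $\dim B+1$.*
2. *If $N(Z)^\sigma=0$, it is a $\partial\bar\partial$-manifold.*
3. *If $M\subset B$ is a submanifold with $M\cap\sigma M=\emptyset$, then $(\mathcal O(D)|_M)_q$ is a submanifold of $X$.*

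*Proof.* (1) Since $\sigma$ has a fixed point in $\widehat Z$, loops in $X$ based at its image lift to loops. So $\pi_1(\widehat Z)\to\pi_1(X)$ is onto. Since $B$ is simply connected, $\pi_1(\widehat Z)=\pi_1(Z)$ is generated by loops in the fiber $E_b$ over a fixed point $b\in B$. The strict transform of $E_b$ is isomorphic to $E_b$, and it maps to $X$ through $E_b/\sigma\cong\mathbb P^1$. These loops therefore become trivial in $X$.

(2) This is Lemma 2.1.4.

(3) The submanifold $p^{-1}(M)$ is disjoint from its image under $\sigma$, and hence from $\Phi$. The blow-up and the quotient map are both isomorphisms near it. ∎

**Corollary 3.1.2.** *If $B$ is a surface and $D^2\neq0$, then $X(B,D)$ is a simply connected $\partial\bar\partial$-threefold.*

*Proof.* We have $H^1(B,\mathbb C)=0$, and (3.1) gives $\int_B\gamma\bar\gamma=4\pi^2D^2\ne0$. Apply Proposition 2.3.1 with $\Gamma=\langle\sigma\rangle$, and then Proposition 3.1.1. ∎

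## 3.2 Embedding theorems

**Theorem 3.2.1.** *Every principal elliptic bundle $S$ over a compact Riemann surface $C$ is a smooth divisor in a simply connected $\partial\bar\partial$-threefold.*

*Proof.* We first write $S$ in the form $L_q$. Let $E=\mathbb C/\Lambda$ be its fiber. The characteristic class of $S$ in $H^2(C,\Lambda)\cong\Lambda$ is a multiple of some primitive vector $\lambda$. Identifying $\mathbb C/\mathbb Z\lambda$ with $\mathbb C^*$, we get $E=\mathbb C^*/q^{\mathbb Z}$ and an exact sequence
$$H^1(C,\mathcal O^*)\to H^1(C,\mathcal O(E))\to H^2(C,\Lambda/\mathbb Z\lambda).$$
The class of $S$ maps to zero on the right. Hence $S=L_q$ for a line bundle $L$ on $C$. Write $L=\mathcal O_C(\sum_i n_ip_i)$, with distinct points $p_i$ and with the $n_i$ not all zero. This is possible even when $L$ is trivial, by taking the divisor of a nonconstant meromorphic function.

Next we construct $B$. Map $C$ birationally onto a curve $C_0\subset\mathbb P^2$. Linear involutions generate $\operatorname{PGL}_3(\mathbb C)$, which preserves no curve. So there is a linear involution $\sigma$ with $\sigma C_0\neq C_0$. Blow up all singular points of $C_0\cup\sigma C_0$, and repeat with the strict transform until it is smooth. Each center is $\sigma$-stable. We obtain a rational surface with an involution, containing disjoint smooth curves $C$ and $\sigma C$.

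Let $B$ be the blow-up of this surface at the points $p_i$ and $\sigma p_i$. It is simply connected, and $\sigma$ still fixes a general point of its fixed line in $\mathbb P^2$. Let $R_i$ be the exceptional curve over $p_i$, and put
$$D=\sum_in_i\,(R_i-\sigma R_i).$$
Then $\sigma^*D=-D$ and $D^2=-2\sum_i n_i^2\ne0$. The strict transform of $C$ is disjoint from its image, and $\mathcal O(D)$ restricts to $L$ on it. Corollary 3.1.2 and Proposition 3.1.1(3) complete the proof. ∎

If we do not restrict the codimension, the base can have any dimension.

**Theorem 3.2.2.** *Let $L$ be a line bundle on a projective manifold $M$, and let $0<|q|<1$. Then $L_q$ is a submanifold of a simply connected $\partial\bar\partial$-manifold.*

*Proof.* Write $L=L_1\otimes L_2^{-1}$ with $L_1,L_2$ very ample. For large $m$, choose embeddings $\varphi_j:M\to\mathbb P^m$ with $\varphi_j^*\mathcal O(1)=L_j$, whose images lie in disjoint linear subspaces. Let $B=\mathbb P^m\times\mathbb P^m$, let $\sigma$ exchange the factors, and put
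$$D=\Pi\times\mathbb P^m-\mathbb P^m\times\Pi$$
for a hyperplane $\Pi$. Embed $M$ in $B$ by $(\varphi_1,\varphi_2)$. Then $M\cap\sigma M=\emptyset$ and $\mathcal O(D)|_M=L$.

With the Fubini–Study metric on $\mathcal O(D)$, the form $\gamma$ is a nonzero imaginary multiple of $x-y$. Propositions 2.3.2 and 3.1.1 apply. ∎

## 3.3 Application to blow-ups

**Theorem 3.3.1.** *For every $n\ge4$ there are a simply connected $\partial\bar\partial$-manifold $X$ of dimension $n$ and a smooth surface $S\subset X$ such that the blow-up $\widetilde X$ along $S$ has odd $b_3$. Consequently, the $\partial\bar\partial$-lemma is a bimeromorphic invariant of $n$-dimensional manifolds if and only if $n\le3$.*

*Proof.* Let $S$ be the standard Hopf surface, so that $b_1(S)=1$. By Theorem 3.2.1, it lies in a simply connected $\partial\bar\partial$-threefold $X_0$. Put $X=X_0\times\mathbb P^{n-3}$, and regard $S$ as $S\times\{\mathrm{pt}\}$. Its codimension is $n-2\ge2$, so
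$$b_3(\widetilde X)=b_3(X)+b_1(S).$$
Since $b_3(X)$ is even, $b_3(\widetilde X)$ is odd, and $\widetilde X$ is not a $\partial\bar\partial$-manifold. The invariance for $n\le3$ is the known result of [YY], see also [RYY, St1]. ∎

## 3.4 Examples

**Example 3.4.1.** The simplest instance needs no resolution of curves. Let $B$ be the blow-up of $\mathbb P^2$ at two points exchanged by a linear involution. Let $R$ be one of the two exceptional curves, and put $D=R-\sigma R$. Then $D^2=-2$ and $\mathcal O(D)|_R=\mathcal O(-1)$. Thus $X(B,D)$ is a simply connected $\partial\bar\partial$-threefold containing $(\mathbb C^2\setminus\{0\})/q^{\mathbb Z}$.

**Example 3.4.2.** The ambient threefold can have trivial canonical bundle. On the Hirzebruch surface $\mathbb F_2$, the system $|-2K|$ has no base points and has degree zero on the negative section. A general member is therefore smooth and disjoint from that section. Let $B$ be the double cover branched along it, with covering involution $\sigma$.

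Then $B$ is a K3 surface, and its holomorphic $2$-form satisfies $\sigma^*\Omega_B=-\Omega_B$. The negative section splits into disjoint rational curves $C$ and $\sigma C$, each of square $-2$. For $D=C-\sigma C$ we have $D^2=-4$. So $X(B,D)$ is a simply connected $\partial\bar\partial$-threefold containing the Hopf surface $\mathcal O_{\mathbb P^1}(-2)_q$.

The $(3,0)$-form $\Omega_B\wedge\omega$ on $Z$ vanishes nowhere and is $\sigma$-invariant. It is closed, because $\Omega_B\wedge\gamma=0$ on a surface. Here $\Phi$ is a union of curves, so the pullback of this form to $\widehat Z$ vanishes simply along the exceptional divisor. That divisor is the ramification divisor of $\widehat Z\to X(B,D)$. Hence the form descends to a nowhere vanishing holomorphic $3$-form on $X(B,D)$.

# Chapter 4. The Frölicher spectral sequence of a blow-up

The Frölicher spectral sequence of a surface always degenerates at $E_1$, so here we need submanifolds of higher dimension. We first embed one three-dimensional nilmanifold in a $\partial\bar\partial$-fourfold. We then find nilmanifolds with arbitrarily long differentials inside its powers.

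## 4.1 A nilmanifold in a ∂∂̄-fourfold

Let $G$ be $\mathbb C^3$ with the product
$$(z_1,z_2,w)(z_1',z_2',w')=(z_1+z_1',\ z_2+z_2',\ w+w'+\bar z_2z_1').$$
Left translations are holomorphic. Put $F=\mathbb Z[i]^3\backslash G$ and $E=\mathbb C/\mathbb Z[i]$. Then $F$ is a principal $E$-bundle over $E^2$, with left-invariant connection form
$$\omega=dw-\bar z_2\,dz_1,\qquad\gamma=dz_1\wedge d\bar z_2 .$$

**Proposition 4.1.1.** *The nilmanifold $F$ is a submanifold of a $\partial\bar\partial$-fourfold $W$.*

*Proof.* The map $g(z_1,z_2,w)=(iz_1,-iz_2,-w)$ is a holomorphic automorphism of the group $G$ that preserves the lattice. It generates a group $\Gamma$ of order four acting on $F$, and $g^*\omega=-\omega$. The eigenvalues of $g$ on $H^1(E^2,\mathbb C)$ are $\pm i$, and $\int_{E^2}\gamma\bar\gamma\ne0$. Proposition 2.3.1 gives $N(F)^\Gamma=0$.

Let $g$ act on an elliptic curve $E'$ by a translation of order four, and put $W=(F\times E')/\Gamma$. The action is free, and $F\times\{0\}$ embeds in $W$. The $E'$-invariant forms on $F\times E'$ are four shifted copies of $A_F$, and $g$ acts on each as it does on $A_F$. By Proposition 2.2.1,
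$$N(W)=N(F\times E')^\Gamma\cong\bigl(N(F)^\Gamma\bigr)^{\oplus4}=0.\qquad∎$$

## 4.2 Nilmanifolds attached to paths

Fix $r\ge1$ and put $k=3r-2$. Consider the path with vertices $0,\dots,k$ and edges $e=1,\dots,k$, where $e$ joins $e-1$ to $e$. Call an edge *blue* if $e\equiv1\pmod3$, and *red* otherwise. There are $r$ blue edges. They are separated by $r-1$ pairs of adjacent red edges.

Name the ends of each edge $a_e,b_e$, taking $a_e$ even if $e$ is red and $a_e$ odd if $e$ is blue. The map
$$E^{k+1}\to(E^2)^k,\qquad(x_0,\dots,x_k)\mapsto(x_{a_e},x_{b_e})_{e},$$
is an embedding. Let $Y_r\subset F^k$ be the preimage of its image under $F^k\to(E^2)^k$. It is a nilmanifold with a left-invariant coframe of $(1,0)$-forms $dx_j,\omega_e$ satisfying
$$d\omega_e=dx_{a_e}\wedge d\bar x_{b_e}.$$

**Proposition 4.2.1.** *The differential $d_r$ of the Frölicher spectral sequence of $Y_r$ is nonzero.*

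The proof uses the classical relation between two-step nilpotent Lie algebras and matching complexes, surveyed in [Wa]. Invariant forms compute all of the Dolbeault cohomology of a nilmanifold with left-invariant complex structure [HST]. We need only the elementary fact that they form a direct summand.

*Proof.* Express a form in the invariant coframe, and replace each coefficient by its mean over $Y_r$. This operation preserves bidegrees. It commutes with $d$, because left-invariant vector fields are divergence free. So the invariant forms are a direct summand of $A_{Y_r}$. It suffices to find a direct summand of the invariant forms on which $d_r\ne0$.

Put $\xi_j=dx_j$ for even $j$ and $\xi_j=d\bar x_j$ for odd $j$. Put $\eta_e=\omega_e$ for red $e$ and $\eta_e=\bar\omega_e$ for blue $e$. The invariant forms are the exterior algebra on the $\xi_j$, the $\eta_e$ and their conjugates. We have
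$$d\eta_e=\bar\partial\eta_e=\xi_{a_e}\xi_{b_e}\quad(e\text{ red}),\qquad d\eta_e=\partial\eta_e=\xi_{a_e}\xi_{b_e}\quad(e\text{ blue}).$$
Give the $\xi_j$ and $\bar\xi_j$ independent weights. Give each $\eta_e$ and $\bar\eta_e$ the weight of its differential. Both $\partial$ and $\bar\partial$ preserve weights. Hence the space $P$ of forms having the weight of $\xi_0\cdots\xi_k$ is a direct summand.

A basis of $P$ is indexed by the matchings $\mu$ of the path, that is, the sets of pairwise disjoint edges:
$$m_\mu=\bigwedge_{e\in\mu}\eta_e\ \wedge\bigwedge_{j\text{ not covered by }\mu}\xi_j .$$
The operator $\partial$ is a signed sum over the ways of deleting one blue edge. The operator $\bar\partial$ does the same with red edges. Let $(p_0,q_0)$ be the bidegree of $m_\emptyset$. A matching with $s$ blue and $s'$ red edges has bidegree $(p_0-s,q_0-s')$.

We first compute the $\partial$-cohomology. Fix the red edges of $\mu$. There are at most $r-1$ of them, and each meets exactly one blue edge. So at least one blue edge meets none of them. The corresponding $\partial$-complex is a tensor product, over the blue edges that meet none of them, of the acyclic complexes $\mathbb C\eta_e\to\mathbb C\xi_{a_e}\xi_{b_e}$. Thus $P$ has no $\partial$-cohomology, and therefore $H(P)=0$.

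We now compute the $\bar\partial$-cohomology. Fix the blue edges of $\mu$. The corresponding $\bar\partial$-complex is a tensor product over the $r-1$ red pairs. The factor of a pair depends on its two blue neighbors:

- If neither is in $\mu$, the factor is a surjection $\mathbb C^2\to\mathbb C$. Its cohomology is a line, spanned by a combination of matchings with one red edge.
- If exactly one is in $\mu$, the factor is an isomorphism $\mathbb C\to\mathbb C$, and it is acyclic.
- If both are in $\mu$, the factor is $\mathbb C$, with no red edge.

So the cohomology vanishes unless $\mu$ contains all the blue edges or none of them. The page $E_1(P)$ consists of two lines, in bidegrees
$$(p_0-r,\ q_0)\qquad\text{and}\qquad(p_0,\ q_0-r+1).$$
Since $H(P)=0$, these lines must cancel. The only differential that can join them is $d_r$. ∎

## 4.3 Application to degeneration

**Theorem 4.3.1.** *Let $r\ge1$ and $n\ge12r-7$. There is a $\partial\bar\partial$-manifold of dimension $n$ whose blow-up along a submanifold has nonzero Frölicher differential $d_r$. Consequently, degeneration at $E_r$ is not a bimeromorphic invariant for any $r\geq1$. Degeneration at $E_1$ is a bimeromorphic invariant of $n$-dimensional manifolds if and only if $n\le4$.*

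*Proof.* Let $k=3r-2$. By Proposition 4.1.1, the product
$$X=W^k\times\mathbb P^{\,n-4k}$$
is a $\partial\bar\partial$-manifold, and $n-4k\ge1$. Its Frölicher spectral sequence degenerates at $E_1$. It contains $Y_r\subset F^k\times\{\mathrm{pt}\}$ with codimension at least $2$.

By Theorem 2.1.2(2,3), the spectral sequence of the blow-up along $Y_r$ contains a shifted copy of that of $Y_r$ as a direct summand. Proposition 4.2.1 gives $d_r\ne0$.

For $r=1$ this covers every $n\ge5$. The invariance for $n\le4$ is proved in [RYY]. ∎

# Bibliography

[AK] D. Angella and H. Kasuya, *Bott–Chern cohomology of solvmanifolds*, Ann. Global Anal. Geom. 52 (2017).

[Al] L. Alessandrini, *Proper modifications of generalized p-Kähler manifolds*, J. Geom. Anal. 27 (2017).

[ASTT] D. Angella, T. Suwa, N. Tardini and A. Tomassini, *Note on Dolbeault cohomology and Hodge structures up to bimeromorphisms*, Complex Manifolds 7 (2020).

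[BR] L. Bigalke and S. Rollenske, *Erratum to: The Frölicher spectral sequence can be arbitrarily non-degenerate*, Math. Ann. 358 (2014).

[CE] C. Chevalley and S. Eilenberg, *Cohomology theory of Lie groups and Lie algebras*, Trans. Amer. Math. Soc. 63 (1948).

[DGMS] P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, *Real homotopy theory of Kähler manifolds*, Invent. Math. 29 (1975).

[Ho] T. Höfer, *Remarks on torus principal bundles*, J. Math. Kyoto Univ. 33 (1993).

[HST] K. Hasegawa, L. Sillari and A. Tomassini, *Invariant forms compute the Dolbeault cohomology of complex nilmanifolds*, arXiv:2607.26786.

[Ja] M. R. Jahnke, *Top-degree solvability for hypocomplex structures and the cohomology of left-invariant involutive structures on compact Lie groups*, doctoral dissertation, University of São Paulo, 2018.

[Me] L. Meng, *The heredity and bimeromorphic invariance of the ∂∂̄-lemma property*, C. R. Math. Acad. Sci. Paris 359 (2021).

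[RYY] S. Rao, S. Yang and X. Yang, *Dolbeault cohomologies of blowing up complex manifolds*, J. Math. Pures Appl. 130 (2019).

[St1] J. Stelzig, *The double complex of a blow-up*, Int. Math. Res. Not. (2021).

[St2] J. Stelzig, *On the structure of double complexes*, J. Lond. Math. Soc. 104 (2021).

[Vo] C. Voisin, *Miroirs et involutions sur les surfaces K3*, Astérisque 218 (1993).

[Wa] M. L. Wachs, *Topology of matching, chessboard, and general bounded degree graph complexes*, Algebra Universalis 49 (2003).

[YY] S. Yang and X. Yang, *Bott–Chern blow-up formulae and the bimeromorphic invariance of the ∂∂̄-lemma for threefolds*, Trans. Amer. Math. Soc. 373 (2020).
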